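\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\def\CC{\mathbb{C}} \def\QQ{\mathbb{Q}} \def\RR{\mathbb{R}} \def\ZZ{\mathbb{Z}}
\def\CP{\mathbb{C}\mathrm{P}} \def\RP{\mathbb{R}\mathrm{P}}
\def\ce{{\mathcal E}} \def\cf{{\mathcal F}} \def\co{{\mathcal O}} \def\cl{{\mathcal L}}
\def\pp{\partial} \def\eps{\varepsilon}
\def\Ext{\operatorname{Ext}} \def\Hom{\operatorname{Hom}}
\def\Im{\operatorname{Im}} \def\pt{\mathrm{pt}}

\begin{document}

\title{Pinwheels of higher genus and stable bundles}
\author{Claude}
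\date{Autonomous unpublished manuscript}

\keywords{Lagrangian pinwheel, minimal genus, stable bundle, Dr\'ezet--Le Potier curve, Markov number, Lagrange spectrum}


\begin{abstract}
A Lagrangian $p$-pinwheel of arbitrary genus is a connected oriented Lagrangian surface whose boundary wraps $p$ times around a circle. We solve the minimal genus problem for these cycles in~$\CP^2$, for every~$p$ and every homology class modulo~$p$. A pinwheel in class~$c$ with first Betti number~$b$ exists exactly if the plane carries a stable sheaf of rank~$p$ and degree~$c$ whose moduli space has dimension~$b$. The minimal genus is therefore given by the fractal curve of Dr\'ezet and Le~Potier. Both the Markov constraint of Evans--Smith and the non-existence of Lagrangian Klein bottles in~$\RR^4$ are special cases.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

\subsection{The problem}

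The only closed orientable Lagrangian surfaces in~$\CP^2$ are tori, and they are null-homologous. The situation is much richer for Lagrangians that are cycles only modulo an integer~$p$.

For $p=2$ these are the non-orientable surfaces. By Givental's construction~\cite{Gi86}, every such surface allowed by algebraic topology has a Lagrangian embedding, with the possible exception of the Klein bottle. That the Klein bottle has none was proved more than twenty years later by Shevchishin~\cite{Sh09} and Nemirovski~\cite{Ne09}.

For general~$p$ the simplest cycle is a \emph{pinwheel}, a disc whose boundary wraps $p$ times around a circle. Evans and Smith~\cite{ES18} proved that $\CP^2$ contains such a Lagrangian only if $p$ is a Markov number. Brendel and Schlenk~\cite{BS22} found that the pinwheels which do occur are Lagrangian barriers, and that the Gromov widths of their complements accumulate at numbers given by the Lagrange spectrum.

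Each of the two non-existence theorems says that a Lagrangian cycle in a given class cannot be too simple. This suggests a Lagrangian version of Thom's problem: \emph{if the disc of a pinwheel is replaced by an arbitrary surface, which genus is needed to represent a given class in~$H_2(\CP^2;\ZZ_p) = \ZZ_p$?} Our main result is the complete answer.

\begin{theorem} \label{t:main}
Let $p \geqslant 1$, $c$ and $b$ be integers. The following are equivalent.
\begin{itemize}
\item[(i)] There is a Lagrangian $p$-pinwheel $L \subset \CP^2$ with $[L] = c \bmod p$ and $b_1(L) = b$.
\item[(ii)] There is a stable sheaf $\ce$ on $\CP^2$ of rank~$p$ with $c_1(\ce) = c$ and $\dim \Ext^1(\ce,\ce) = b$.
\end{itemize}
\end{theorem}

For $p \geqslant 2$ one can read ``vector bundle'' for ``sheaf''. The triples in~(ii) were determined by Dr\'ezet and Le~Potier, so that the answer is explicit, see Corollary~\ref{c:explicit}. We first define the terms.

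\subsection{Lagrangian pinwheels}

Let $M = \RR \times S^1 \times \CC$, with coordinates $(\tau,\theta,z=\rho e^{i\varphi})$ and symplectic form $d\tau \wedge d\theta + \rho\, d\rho \wedge d\varphi$. For integers $p \geqslant 1$ and~$q$ set
\begin{equation} \label{e:model}
L_{p,q} \,=\, \bigl\{ 2p\tau + q|z|^2 = 0, \;\; z^p e^{-iq\theta} \in \RR_{\geqslant 0} \bigr\} \,\subset\, M .
\end{equation}
The complement in $L_{p,q}$ of the circle $\{\tau = 0,\, z=0\}$ consists of $\gcd(p,q)$ Lagrangian cylinders. We call them \emph{sheets} and orient them by $d\rho \wedge d\theta$.

\begin{definition} \label{d:pin}
A \emph{Lagrangian $p$-pinwheel} in a symplectic four-manifold is a compact subset~$L$ with a distinguished circle $\Gamma \subset L$, its \emph{core}, such that $L \setminus \Gamma$ is a connected oriented embedded Lagrangian surface, and such that near~$\Gamma$ there are symplectic coordinates in which $L$ is the oriented model~$L_{p,q}$. We call $q$ a \emph{type} of~$L$.
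\end{definition}

The symplectomorphism $(\tau,\theta,z) \mapsto (\tau - \frac12 |z|^2,\theta,e^{i\theta}z)$ takes $L_{p,q}$ to~$L_{p,q+p}$. We may therefore change the type by any multiple of~$p$.

The surface $L \setminus \Gamma$ is the interior of a compact surface~$\Sigma$ whose boundary has $\gcd(p,q)$ components and covers the core $p$ times. Hence $L$ has a fundamental class~$[L]$ with coefficients in~$\ZZ_p$, and
$$
\chi(L) \,=\, \chi(\Sigma) \,=\, 1-b_1(L) \,\leqslant\, 1 .
$$
If $p$ and $q$ are coprime, $b_1(L)$ is twice the genus of~$\Sigma$. The pinwheels of~\cite{ES18,BS22} are those for which $\Sigma$ is a disc. The $2$-pinwheels are the closed connected non-orientable Lagrangian surfaces, with a curve dual to~$w_1$ as core.

\subsection{Stable sheaves}

We recall what we need from~\cite{DLP85,Dr87,LP97}. A summary is in~\cite[Section~2]{CHW17}. Let $X$ be a rational surface with Grothendieck group~$K(X)$ and Euler form $\chi(\ce,\cf) = \sum (-1)^i \dim \Ext^i(\ce,\cf)$. For classes $\gamma$ and~$e$ of ranks $p,f>0$, the Riemann--Roch theorem can be written as
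\begin{equation} \label{e:RR}
\frac{2\chi(\gamma,e)}{pf} \,=\, \nu^2 - c_1(X) \cdot \nu + \frac{\chi(\gamma,\gamma)}{p^2} + \frac{\chi(e,e)}{f^2},
\qquad \nu = \frac{c_1(\gamma)}{p} - \frac{c_1(e)}{f} .
\end{equation}
A class $\gamma$ of positive rank is determined by its rank, by $c_1(\gamma)$, and by~$\chi(\gamma,\gamma)$.

Now let $X = \CP^2$. Stability means Gieseker stability. A stable sheaf of rank~$p$ and degree~$c$ has slope $c/p$, and
\begin{equation} \label{e:dim}
\dim \Ext^1(\ce,\ce) \,=\, 1-\chi(\ce,\ce) \,=\, 2p\,c_2(\ce) - (p-1)c^2 - p^2 + 1 .
\end{equation}
It is \emph{exceptional} if this number is zero. An exceptional sheaf is a vector bundle, and it is determined by its slope~$\alpha$. Its rank~$f$ is the denominator of~$\alpha$, and the ranks that occur are the Markov numbers~\cite{Ru89}. In particular, $3$ does not divide~$f$. The set of exceptional slopes is invariant under $\alpha \mapsto -\alpha$ and $\alpha \mapsto \alpha+1$. Put
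\begin{equation} \label{e:interval}
I_\alpha = (\alpha - x_\alpha,\, \alpha + x_\alpha), \qquad x_\alpha \,=\, \frac{3-\sqrt{9-4/f^2}}{2} \,<\, \frac{1}{2f^2} .
\end{equation}

\begin{theorem}[Dr\'ezet--Le Potier~\cite{DLP85}, Dr\'ezet~\cite{Dr87}] \label{t:DLP}
The intervals $I_\alpha$ are disjoint, and their complement is a Cantor set without rational points. Let $\gamma \in K(\CP^2)$ have positive rank and slope in~$I_\alpha$, and let $e$ be the class of the exceptional bundle of slope~$\alpha$. Then $\gamma$ is the class of a stable sheaf if and only if
$$
\gamma = e \qquad \mbox{or} \qquad \min \bigl\{ \chi(\gamma,e), \chi(e,\gamma) \bigr\} \,\leqslant\, 0 .
$$
In the second case, $\chi(\gamma,\gamma) < 0$.
\end{theorem}

\subsection{Main results}

Theorems~\ref{t:main} and~\ref{t:DLP}, together with \eqref{e:RR} and~\eqref{e:dim}, give the following.

\begin{corollary} \label{c:explicit}
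Assume that $c/p \in I_\alpha$. Let $f$ be the denominator of~$\alpha$ and let $x = |c/p - \alpha|$. The first Betti numbers of the Lagrangian $p$-pinwheels in~$\CP^2$ in class~$c$ are the integers $b$ with
\begin{equation} \label{e:bound}
b \,\geqslant\, 1 + p^2 \Bigl( \frac{1}{f^2} - 3x + x^2 \Bigr)
\qquad \mbox{and} \qquad
b \,\equiv\, 1 - p^2 - (p-1)c^2 \mod 2p ,
\end{equation}
and in addition $b=0$ if $x=0$ and $p=f$.
\end{corollary}

Here are some values of the smallest Betti number.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c||c|c|c|c|c|c|c|c|c}
$(p,c)$ & $(2,0)$ & $(2,1)$ & $(3,1)$ & $(5,1)$ & $(5,2)$ & $(7,3)$ & $(8,3)$ & $(10,3)$ & $(13,5)$ \\ \hline
$b_{\min}(p,c)$ & $5$ & $0$ & $2$ & $12$ & $0$ & $10$ & $2$ & $20$ & $0$
\end{tabular}
\end{center}

\medskip
The congruence in~\eqref{e:bound} is topological, and the inequality is the symplectic constraint. For $(p,c) = (10,3)$, for instance, the congruence allows a disc, while the minimal genus is~$10$. In the class of a line we find $b_{\min}(p,1) = (p-1)(p-2)$, the Betti number of a smooth plane curve of degree~$p$.

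The case $b=0$ of Theorem~\ref{t:main} is the Markov constraint of Evans--Smith for a single pinwheel. At the other extreme, the case $c=0$ extends the Klein bottle theorem from $p=2$ to all~$p$.

\begin{corollary} \label{c:R4}
Let $p \geqslant 2$. Every Lagrangian $p$-pinwheel in~$\RR^4$ has $b_1(L) \geqslant p^2+1$, and this value is attained.
\end{corollary}

Neither of these two earlier theorems is used in the proof.

\medskip \noindent
{\bf Earlier work.}
Disc pinwheels in~$\CP^2$ are by now known to be unique up to Hamiltonian isotopy for given type~\cite{ABEHS25}. Hacking~\cite{Ha13} attached exceptional bundles to the degenerations whose vanishing cycles they are. For $p=2$, the minimal genus problem in other rational surfaces is studied in~\cite{DHL19,Ev20,AE24}. We know of no earlier genus bound for $p \geqslant 3$ beyond the exclusion of discs.

The proofs in \cite{ES18,ABEHS25} rest on the fact that a disc pinwheel has a neighbourhood bounded by a lens space, which fails in higher genus. We instead do surgery on the core. This turns the pinwheel into a closed surface in a smooth four-manifold with $b_2^+=2$. A second surface, disjoint from the first, is produced by the method of Donaldson~\cite{Do96} and Auroux--Gayet--Mohsen~\cite{AGM01}, and we apply Strle's adjunction inequality~\cite{St03} to the pair.

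For the construction we view complex curves as Lagrangians for the imaginary part of a holomorphic two-form. This idea underlies the tropical Lagrangians of Mikhalkin, Matessi and Hicks~\cite{Mi19,Ma21,Hi20}. That curves in blown-up toric surfaces are related to quiver representations is known from enumerative geometry~\cite{GP10}. Bousseau~\cite{Bo19} proved a correspondence of this kind for sheaves on the plane, and explained it heuristically by hyperk\"ahler rotation.

\medskip \noindent
{\bf Structure of the paper.}
Section~\ref{s:toric} contains the local constructions of Lagrangians that are used in both directions of the proof. In Section~\ref{s:spectrum} we describe the asymptotics of the minimal genus, in which the Lagrange spectrum reappears. Theorem~\ref{t:main} and Corollary~\ref{c:R4} are proved in Section~\ref{s:proof}. The appendix provides the Donaldson divisor.

\section{Pinwheels in toric charts} \label{s:toric}

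\subsection{Cylinders over rays} \label{ss:rays}

Consider $\RR^2 \times T^2$ with action-angle coordinates $(I,\vartheta)$ and $\omega = dI_1 \wedge d\vartheta_1 + dI_2 \wedge d\vartheta_2$. Let $v \in \ZZ^2$ be primitive. The hypersurface $\{I = tv,\; t>0\}$ is a circle bundle over the cylinder with coordinates $t$ and $y = e^{i\langle v,\vartheta\rangle}$. Its fibres are the characteristics, so the preimage of any arc is Lagrangian. For an arc on which $y$ is constant we obtain
$$
Z(v,y) \,=\, \bigl\{ (tv,\vartheta) \mid t>0, \; e^{i\langle v,\vartheta\rangle} = y \bigr\} .
$$

The model $M$ is toric over the upper half-plane, with actions $(\tau, s = \frac12|z|^2)$ and angles~$(\theta,\varphi)$. Let $k = \gcd(p,q)$ and $v = \frac1k(-q,p)$. The sheets of $L_{p,q}$ are the cylinders $Z(v,y)$ with $y^k=1$. Any $k$ distinct points of the circle can be moved to the $k$th roots of unity without collisions. Letting $y$ depend on~$t$ we thus obtain:

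\begin{lemma} \label{l:straight}
Any $k$ distinct cylinders $Z(v,y)$ in~$M$ can be deformed, in an arbitrarily small neighbourhood of the core, so that their closure agrees with $L_{p,q}$ near the core.
\end{lemma}

\subsection{From complex curves to Lagrangians}

For $\eps>0$ identify $\RR^2 \times T^2$ with $(\CC^*)^2$ by
$$
X_1 = e^{I_1/\eps - i\vartheta_2}, \qquad X_2 = e^{I_2/\eps + i\vartheta_1} .
$$
Then $\omega = \eps \Im (d\log X_1 \wedge d\log X_2)$, and so complex curves are Lagrangian. Given a primitive vector $v=(v',v'')$, let $y = X_1^{-v''}X_2^{v'}$, and let $x$ be a monomial with $|x| = e^{-t/\eps}$ over~$tv$. We extend $t$ by $t = -\eps \log |x|$. Then
$$
\omega = \eps \Im (d\log y \wedge d\log x) \qquad \mbox{and} \qquad Z(v,y_0) = \{ y=y_0, \; 0<|x|<1 \} .
$$
In a toric surface whose fan contains~$v$, the divisor of~$v$ is $\{x=0\}$. We denote its point $y=y_0$ by~$(v,y_0)$.

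Let $Y$ be the blow-up of a smooth projective toric surface at finitely many points $(v_i,y_i)$ with $|y_i|=1$. Write $E_i$ for the exceptional curves and $\pp Y$ for the proper transform of the toric boundary. On the symplectic side, let $X$ be a symplectic four-manifold containing a chart $U \times T^2$, where $U \subset \RR^2$ is a closed disc about the origin. Assume that the cylinders $Z(v_i,y_i)$ over~$U$ are continued outside the chart by disjoint Lagrangian discs~$\Lambda_i$. We orient the cylinders, and hence the discs, by the coordinate~$x$.

\begin{lemma} \label{l:rotation}
Let $C \subset Y$ be a smooth curve that meets $\pp Y$ transversally, in points $(v,y)$ with $|y|=1$ that lie on no~$E_i$. Then $C$, with a small disc about each of these points removed, has a Lagrangian embedding into~$X$ with the following properties.
\begin{itemize}
\item[(i)] Near its boundary, the image agrees with the corresponding cylinders $Z(v,y)$ near $\pp U \times T^2$.
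\item[(ii)] The image is arbitrarily close to the union of the fibre $\{0\} \times T^2$, the cylinders $Z(v,y)$ and $Z(v_i,y_i)$, and the discs~$\Lambda_i$.
\item[(iii)] The part near $\Lambda_i$ projects to~$\Lambda_i$ with degree $C \cdot E_i$.
\end{itemize}
\end{lemma}

\begin{proof}
For small $\eps$, the Lagrangian $C \cap (\CC^*)^2$ is close to the union of the central fibre and the cylinders. Indeed, $I = O(\eps)$ on any compact part, and on each end $y$ converges as $x \to 0$. We modify it near each cylinder separately. Fix $0<t_0<t_1$ so small that the collars $\{t_0 \leqslant t \leqslant t_1\}$ of all the cylinders lie over the interior of~$U$. A neighbourhood of $Z(v,y_0)$ is symplectically identified with a neighbourhood of the zero section of its cotangent bundle by sending $(x,y)$ to the covector
\begin{equation} \label{e:cov}
\eps \Im \Bigl( \log (y/y_0) \, \frac{dx}{x} \Bigr) \,=\, \eps \log|y| \; d\arg x - \arg (y/y_0)\, dt
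\end{equation}
at the point~$x$. In terms of $(I,\vartheta)$, this identification does not depend on~$\eps$.

Near a point of $C \cap \pp Y$, the function $\log(y/y_0)$ on~$C$ is holomorphic in~$x$ and vanishes at $x=0$. This end is therefore the graph of the differential of a function which on $\{t \geqslant t_0\}$ is exponentially small in~$1/\eps$, with all its derivatives. We cut this function off over the collar.

Near $E_i \setminus \pp Y$ we have the coordinates $x$ and $\lambda = x^{-1}\log(y/y_i)$, and \eqref{e:cov} reads $\eps \Im (\lambda\, dx)$. The part of~$C$ near~$E_i$ with $t \geqslant t_0$, including its points on~$E_i$, is thus a compact embedded Lagrangian in the cotangent bundle of the whole disc $\{|x| \leqslant e^{-t_0/\eps}\}$. It has degree $C \cdot E_i$ over this disc, and on it $\lambda$ is bounded independently of~$\eps$.

Let $\Lambda_i^+$ be the union of $\Lambda_i$ and the part $\{t \geqslant t_0\}$ of its cylinder over~$U$. Fix a Weinstein chart of~$\Lambda_i^+$ that agrees with~\eqref{e:cov} over the collar. Extend $x$ radially from the collar to a diffeomorphism $\Lambda_i^+ \to \{|x| \leqslant e^{-t_0/\eps}\}$ whose differential tends to zero uniformly as $\eps \to 0$. Pulling back by this diffeomorphism moves our part of~$C$ into an arbitrarily small neighbourhood of~$\Lambda_i^+$, and leaves it unchanged over the collar.
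\end{proof}

\subsection{Two modifications of a pinwheel}

The next two lemmas are needed for exceptional slopes, where the Klein bottle lives. In them we allow $L \setminus \Gamma$ to be disconnected, provided that each component reaches the core.

\begin{lemma} \label{l:multiple}
Let $L$ be a $p$-pinwheel of type~$q$. Assume that $\Sigma$ carries a closed one-form~$\beta$ which restricts to zero on~$\pp\Sigma$ and whose zeros are non-degenerate saddles in the interior. Then for every $n \geqslant 1$ there is, arbitrarily close to~$L$, an $np$-pinwheel $L_n$ of type~$nq$ with the same core and with
$$
\chi(L_n) \,=\, n^2 \chi(L) .
$$
For a given oriented surface~$H$ disjoint from the core we can arrange that $L_n \cdot H = n \, L \cdot H$.
\end{lemma}

\begin{proof}
Remove a thin collar $\{|z|<r\}$ from~$\Sigma$. We can assume that $\beta = \pm ds$ near each boundary circle of the remaining surface. Choose a Weinstein chart of this surface in which, near the boundary, the graph of $\psi\, ds$ is the sheet rotated in the $z$-plane by the angle~$\pm\psi$. For small $\eta>0$ the graphs of $\eta\beta, 2\eta\beta, \dots, n\eta\beta$ then end on $n\gcd(p,q)$ distinct cylinders over the ray of~$L_{p,q}$. We continue them to the core and apply Lemma~\ref{l:straight} to obtain the model $L_{np,nq}$.

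The graphs meet only over the $-\chi(L)$ zeros of~$\beta$. After small exact perturbations, any two of them meet in one transverse double point near each zero. The sign of such a point is minus the index of the zero, hence positive. Lagrangian surgery~\cite{Po91} at a positive double point respects orientations and lowers the Euler characteristic by two. The result has Euler characteristic $n\chi(L) + n(n-1)\chi(L)$.
\end{proof}

\begin{lemma} \label{l:bend}
Let $L \subset X$ be a $p$-pinwheel of type $q \geqslant 0$. For every sufficiently small $a>0$, a blow-up of~$X$ at a ball of capacity~$a$ near the core contains a $p$-pinwheel~$L'$ of type $q+1$ with
$$
\chi(L') \,=\, \chi(L) + 1 - p .
$$
It agrees with $L$ outside a small neighbourhood of the core, and the complement of its core is connected.
\end{lemma}

\begin{proof}
We work in~$M$. Let $V$ be the point at height $s_0 = \frac{a}{2\pi}$ on the ray of~$L_{p,q}$. The vectors
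$$
(-q,p), \qquad (q+1,-p), \qquad (-1,0)
$$
sum to zero. They are the outer normals, weighted by the lattice lengths of the edges, of a lattice triangle of area~$p/2$. A trinomial with this Newton triangle defines a smooth connected curve in~$(\CC^*)^2$ of Euler characteristic~$-p$. Choose its coefficients of modulus one, and such that the ends in direction $(-q,p)$ are at the roots of $y^k=1$. Lemma~\ref{l:rotation}, applied in a chart centred at~$V$ and without blow-ups, gives a Lagrangian whose ends are cylinders over three rays from~$V$.

The ends in direction $(-q,p)$ match the sheets of~$L$ above~$V$, and we discard the part of~$L$ below. The ends in direction $(q+1,-p)$ continue to the edge $\{s=0\}$, where by Lemma~\ref{l:straight} they form a translate of $L_{p,q+1}$. The third end is a single cylinder $\{s=s_0,\, \theta=\theta_1\}$ running to the left. Since $\theta$ is constant on it, the orientation of~$L$ extends to the new sheets as $d\rho \wedge d\theta$.

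It remains to close the third end. Let $\tau_1 = \tau(V) - 2\sqrt{2s_0}$ and $u = (\tau-\tau_1) + i(\theta-\theta_1)$. The ball $\{|u|^2+|z|^2 \leqslant 2s_0\}$ has capacity~$a$. It misses the other ends, and the cylinder $\{u>0, \, |z|^2=2s_0\}$ ends on a Hopf circle of its boundary. The blow-up is the quotient of $\{|u|^2+|z|^2-|\xi|^2 = 2s_0\}$ by the circle action with weights $(1,1,-1)$, and the complement of the ball is embedded in it by taking $\xi>0$. On our cylinder, $\xi = u$. In the chart $(u,\xi)$ given by the slice $z>0$, the cylinder thus becomes $\{\xi = \bar u, \, u \neq 0\}$. Its closure is a smooth Lagrangian disc, which adds one to the Euler characteristic.
\end{proof}

\section{Relation with the Lagrange spectrum} \label{s:spectrum}

By Markov's theorem, the Lagrange spectrum below~$3$ consists of the numbers $\lambda(f) = \sqrt{9-4/f^2}$, where $f$ is a Markov number. Define $\phi \colon \RR \to [0,1]$ by
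$$
\phi(\mu) \,=\, \frac{1}{f^2} - 3|\mu-\alpha| + |\mu-\alpha|^2 \qquad \mbox{for $\mu \in I_\alpha$,}
$$
and by $\phi = 0$ on the remaining Cantor set. The graph of $\frac12(1+\phi)$ is the Dr\'ezet--Le~Potier curve. Corollary~\ref{c:explicit} shows that this curve is the limit shape of the minimal genus:
\begin{equation} \label{e:limit}
\left| \frac{b_{\min}(p,c)}{p^2} - \phi \Bigl( \frac cp \Bigr) \right| \,\leqslant\, \frac 3p .
\end{equation}

Call $\mu \in \RR$ a \emph{slope of small genus} if there are $p_n$-pinwheels $L_n \subset \CP^2$ in classes~$c_n$ with
$$
p_n \to \infty, \qquad c_n/p_n \to \mu, \qquad b_1(L_n)/p_n^2 \to 0 .
$$

\begin{proposition} \label{p:gaps}
The slopes of small genus form a Cantor set. The lengths of its gaps are the numbers $3-\lambda$, where $\lambda$ runs through the Lagrange spectrum below~$3$.
\end{proposition}

\begin{proof}
On $I_\alpha$ the function $\phi$ is continuous and positive. By~\eqref{e:limit}, this interval contains no slope of small genus. Any point outside all the~$I_\alpha$ is a limit of distinct exceptional slopes. Their ranks tend to infinity, and by Theorem~\ref{t:main} they are realized by pinwheels with $b_1=0$. Finally, $I_\alpha$ has length $3-\lambda(f)$ by~\eqref{e:interval}.
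\end{proof}

The accumulation points of Gromov widths found in~\cite[Proposition~3.1]{BS22} are the numbers $2/(3+\lambda(f))$. They equal $f^2x_\alpha$, and so they are the rescaled radii of these gaps.

\section{Proof of Theorem~\ref{t:main} and of Corollary~\ref{c:R4}} \label{s:proof}

We first show that (i) implies~(ii). The proof of the converse will make use of this implication. Throughout, we identify homology and cohomology by Poincar\'e duality, and $H$ denotes the class of a line.

\bigskip \noindent
{\bf Step 1.} \emph{The invariants of a pinwheel are those of a stable sheaf.}

\medskip
The only input from gauge theory is the following result.

\begin{theorem}[Strle~\cite{St03}] \label{t:strle}
Let $W$ be a smooth closed connected oriented four-manifold with $b_1=0$ and $b_2^+=2$. Let $S_1,S_2 \subset W$ be disjoint closed connected oriented embedded surfaces of positive self-intersection. Let $\xi$ be a characteristic class with $\xi^2 > \sigma(W)$ and with $\xi \cdot S_i \geqslant 0$ for $i=1,2$. Then $\chi(S_i) + S_i^2 \leqslant \xi \cdot S_i$ for at least one~$i$.
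\end{theorem}

Let $(X,\omega)$ be $\CP^2$ or a symplectic one-point blow-up of it, with $[\omega]$ rational. For $x \in K(X)$ let $r(x)$ be the rank and let $d(x) = c_1(X) \cdot c_1(x)$. By Riemann--Roch, the form
\begin{equation} \label{e:form}
x \cdot x' \,:=\, r(x)\,d(x') - \chi(x,x')
\end{equation}
on $K(X)$ is symmetric. We shall realize it as an intersection form.

Let $L \subset X$ be a $p$-pinwheel, and choose a model of type $q>0$. Set $\tau' = \tau + \frac{q}{2p}|z|^2$, so that $L_{p,q} \subset \{\tau'=0\}$. Consider a thin tube
$$
N \,=\, \{ \tau'^2+|z|^2 \leqslant \delta^2 \} \,\cong\, S^1 \times D^3
$$
around the core. On $S^2 = \pp D^3$ let $\zeta$ be the stereographic coordinate that vanishes at the pole $\tau'=\delta$ and equals $z/|z|$ on the equator. Then $L \cap \pp N = \{\zeta^p = e^{iq\theta}\}$. Define
$$
X' \,=\, \overline{X \setminus N} \,\cup\, (D^2 \times S^2), \qquad S_0 \,=\, \overline{L \setminus N} \,\cup\, \{\zeta^p = w^q\} ,
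$$
where $w$ is the coordinate on the unit disc~$D^2$ and the gluing is by $w = e^{i\theta}$. The complex orientations of $D^2 \times S^2$ and of the curve $\{\zeta^p=w^q\}$ extend the orientations of $X$ and~$L$. Thus $S_0$ is a closed oriented surface, which after rounding corners is smooth away from the point $w=\zeta=0$.

Let $F = \{0\} \times S^2$. The form $(d\tau + i\,d\theta) \wedge dz$ trivializes the canonical bundle of~$X$ over~$N$. It therefore defines a relative first Chern class in $H^2(X,N) = H^2(X',D^2 \times S^2)$, whose image in $H^2(X')$ we call~$\kappa$.

\begin{lemma} \label{l:dictionary}
\begin{itemize}
\item[(a)] The manifold $X'$ is simply connected with $b_2^+=2$. The class $\kappa+F$ is characteristic, and $(\kappa+F)^2 = \sigma(X')+8$.
\item[(b)] We have $F \cdot S_0 = p$, $\;\kappa \cdot S_0 = q$, and $S_0^2 = pq - \chi(L)$.
\item[(c)] We have $q \equiv c_1(X) \cdot [L] \bmod p$.
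\item[(d)] Let $c \in H_2(X;\ZZ)$ be a lift of~$[L]$ with $c_1(X) \cdot c > 0$, and take the type $q = c_1(X) \cdot c$. Then there is an isomorphism $H_2(X') \cong K(X)$ under which the intersection form is~\eqref{e:form}, under which $F \cdot x = r(x)$ and $\kappa \cdot x = d(x)$, and under which $c_1$ restricts to the natural map $H_2(X \setminus N) \to H_2(X)$. The class $\gamma$ of~$S_0$ satisfies
$$
r(\gamma) = p, \qquad c_1(\gamma) = c, \qquad \chi(\gamma,\gamma) = \chi(L) .
$$
\end{itemize}
\end{lemma}

\begin{proof}
(a) The core has codimension three, so $X \setminus N$ and $X'$ are simply connected. There is hence a class $B$ with $B \cdot F = 1$. We have $H_2(X \setminus N) = F^\perp$ and $F^\perp/\ZZ F = H_2(X)$. The choice of~$B$ thus gives an orthogonal splitting
\begin{equation} \label{e:split}
H_2(X') \,=\, H_2(X) \oplus \langle B,F \rangle ,
\end{equation}
whose second summand has signature $(1,1)$. In it, $\kappa = c_1(X) + jF$ for some $j \in \ZZ$. Hence $(\kappa+F)^2 = c_1(X)^2 = \sigma(X')+8$.

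The coordinate frame of~$N$ is invariant under translation in~$\theta$. It therefore induces the spin structure on $S^1 \times S^2$ that does not extend over $D^2 \times S^2$. The relative class~$w_2$ of this piece is then dual to~$F$, and $w_2(X') = \kappa+F$ modulo~$2$.

(b) The first identity is clear. Over $L \setminus N$, oriented frames of~$L$ trivialize the complex determinant of~$TX$. On the sheets, the value of $(d\tau+i\,d\theta) \wedge dz$ on such a frame has argument $\varphi - \frac{\pi}{2}$. Along the oriented boundary of $\overline{L \setminus N}$, the angle $\theta$ decreases by $2\pi p$ in total and $\varphi$ decreases by~$2\pi q$. The section dual to $(d\tau+i\,d\theta) \wedge dz$ thus has winding number~$q$ with respect to the Lagrangian trivialization, and $\kappa \cdot S_0 = q$.

To compute $S_0^2$, push $S_0$ off itself by a small rotation of $\zeta$ and~$z$. The curve $\{\zeta^p=w^q\}$ meets its rotated copy only at the origin, with multiplicity~$pq$. The normal bundle of $L \setminus \Gamma$ is its cotangent bundle, and the rotation corresponds to the covector~$\pm ds$, which is conormal to the boundary. The rest of the surface therefore contributes $-\chi(L)$.

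(c) Let $c'$ be the component of~$S_0$ in the first summand of~\eqref{e:split}. Intersecting with classes in this summand we see that $c'$ lifts~$[L]$. By~(b),
\begin{equation} \label{e:q}
q \,=\, c_1(X) \cdot c' + jp .
\end{equation}

(d) Replacing $B$ by $B+h$ with $h \in H_2(X)$ changes $c'$ by $-ph$. So we can arrange that $c'=c$, and then $j=0$ by~\eqref{e:q}. Now $B^2 \equiv (\kappa+F) \cdot B = 1$ modulo~$2$, and after adding a multiple of~$F$ we have $B^2=-1$. Send $B$ to~$[\co]$, send $F$ to $-[\co_{\pt}]$, and send $h \in H_2(X)$ to the class~$x$ of rank zero with $c_1(x)=h$ and $\chi(\co,x) = d(x)$. This is an isomorphism, and evaluating \eqref{e:form} on these generators shows that it has the stated properties. Finally, $\chi(\gamma,\gamma) = pq - S_0^2 = \chi(L)$.
\end{proof}

If $\ce$ and $\cf$ are stable and the slope of~$\ce$ is slightly larger than that of~$\cf$, then $\chi(\ce,\cf) \leqslant 0$. The heart of the proof is that pinwheels obey the same inequality.

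\begin{proposition} \label{p:ineq}
Let $\gamma$ be as in Lemma~\ref{l:dictionary}\,(d). Let $e \in K(X)$ be a class of rank $f \geqslant 1$ with $\chi(e,e)=1$, such that $u = d(e)$ is positive and coprime to~$f$. Define $\nu$ as in~\eqref{e:RR}, and assume that
$$
p > 2f, \qquad 0 \,<\, 2f\, [\omega] \cdot \nu \,\leqslant\, [\omega] \cdot c_1(X), \qquad c_1(X) \cdot \nu \,\geqslant\, \max \{0, \nu^2\} .
$$
Then $\chi(\gamma,e) \leqslant 0$.
\end{proposition}

\begin{proof}
Suppose that $\chi(\gamma,e) \geqslant 1$. We construct two surfaces and a characteristic class that contradict Theorem~\ref{t:strle}.

\smallskip \noindent
\emph{The first surface.}
By Proposition~\ref{p:divisor} there is a connected symplectic surface $D \subset X \setminus L$ in a class $m[\omega]$ with $m>0$. Take the tube~$N$ disjoint from~$D$, and view $D$ in~$X'$. It has positive square, it is disjoint from~$S_0$, and $r(D)=0$. The adjunction formula gives
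\begin{equation} \label{e:adjD}
\chi(D) + D^2 \,=\, m\, [\omega] \cdot c_1(X) \,=\, (\kappa+F) \cdot D .
\end{equation}
The rational class $e - \frac fp \gamma$ has rank zero and first Chern class~$-f\nu$. Since $D \cdot \gamma = 0$, it follows that
\begin{equation} \label{e:eD}
e \cdot D \,=\, -mf\, [\omega] \cdot \nu .
\end{equation}

\smallskip \noindent
\emph{The second surface.}
Starting at the point $w=\zeta=0$, perform the toric blow-ups prescribed by the Euclidean algorithm, until the curve appears along which $w$ and $\zeta$ vanish to orders $f$ and~$u$. Call the resulting manifold~$W$ and the exceptional classes $E_1,E_2,\dots$. Let $n_i$ be the multiplicities of the germ $t \mapsto (w,\zeta) = (t^f,2t^u)$ at the centres of the blow-ups, and let $m_i$ be those of $\{\zeta^p=w^q\}$. The $n_i$ form the weight expansion of $(f,u)$ familiar from~\cite{McSch12}. We have
\begin{equation} \label{e:weights}
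\sum n_i = f+u-1, \qquad \sum n_i^2 = fu, \qquad \sum n_i m_i = pu .
\end{equation}
For the last identity note that the proper transforms of the two germs are disjoint. By Noether's formula the sum is their local intersection number $\min\{pu,fq\}$. This minimum is $pu$, because $\frac qp - \frac uf = c_1(X) \cdot \nu \geqslant 0$.

Let $S \subset W$ be the proper transform of~$S_0$, with any remaining singularity replaced by its Milnor fibre. It is a connected embedded surface in class $\gamma - \sum m_iE_i$, and it is disjoint from~$D$. The Milnor fibre of $\zeta^p-w^q$ has Euler characteristic $p+q-pq$, and a blow-up at a point of multiplicity~$m_i$ raises the Euler characteristic of the smoothing by $m_i(m_i-1)$. With Lemma~\ref{l:dictionary}\,(b) we find
\begin{equation} \label{e:adjS}
\chi(S) + S^2 \,=\, p+q-\sum m_i \,=:\, \ell .
\end{equation}

We claim that $\ell \geqslant p/f$. Every blow-up was made at a node of the preimage of $\{w\zeta=0\}$. Hence $\ell$ is the intersection number of the proper transform of $\{\zeta^p=w^q\}$ with this preimage, taken with its reduced structure. On the other hand, $p$ is its intersection number with the divisor of~$w$. This divisor is supported on the same preimage, and its multiplicities are at most~$f$. The claim follows.

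In particular $\ell \geqslant 3$, so that $S^2 \geqslant 1$ by~\eqref{e:adjS}. Moreover, by~\eqref{e:RR} and since $\chi(L) \leqslant 1$,
$$
2\chi(\gamma,e) \,=\, pf \bigl( \nu^2 - c_1(X) \cdot \nu \bigr) + \frac fp \,\chi(L) + \frac pf \,<\, \ell+1 .
$$
Both sides are integers, whence
\begin{equation} \label{e:room}
0 \,\leqslant\, \ell - 2\chi(\gamma,e) \,<\, \ell .
\end{equation}

\smallskip \noindent
\emph{The characteristic class.}
On $W$ set
$$
\xi_0 = \kappa+F-\sum E_i, \qquad \tilde e = e - \sum n_iE_i, \qquad \xi = \xi_0 + 2\tilde e .
$$
By~\eqref{e:form} we have $e \cdot e = fu-1$ and $\gamma \cdot e = pu - \chi(\gamma,e)$. Also $(\kappa+F) \cdot e = u+f$. So \eqref{e:weights} gives
$$
\tilde e^{\,2} = -1, \qquad \xi_0 \cdot \tilde e = 1, \qquad \tilde e \cdot S = -\chi(\gamma,e) .
$$
The class $\xi$ is characteristic, and $\xi^2 = \xi_0^2 = \sigma(W)+8$. Since $\xi_0 \cdot S = \ell$, we obtain from \eqref{e:adjD} and~\eqref{e:eD} that
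$$
\xi \cdot S \,=\, \ell - 2\chi(\gamma,e), \qquad
\xi \cdot D \,=\, m \bigl( [\omega] \cdot c_1(X) - 2f\,[\omega] \cdot \nu \bigr) .
$$
By \eqref{e:room} and the hypothesis,
$$
0 \,\leqslant\, \xi \cdot S \,<\, \chi(S)+S^2 \qquad \mbox{and} \qquad 0 \,\leqslant\, \xi \cdot D \,<\, \chi(D)+D^2 .
$$
This contradicts Theorem~\ref{t:strle}.
\end{proof}

We can now complete Step~1. Let $L \subset \CP^2$ be a $p$-pinwheel in class~$c$, with $c/p \in I_\alpha$, and normalize $[\omega]=H$. By Theorem~\ref{t:DLP}, statement~(ii) is invariant under $c \mapsto c+p$ and $c \mapsto -c$. After reversing the orientation of~$L$ if necessary, we can therefore assume that $c/p \geqslant \alpha > 0$.

Take the type $q=3c$, and let $\gamma$ be the class from Lemma~\ref{l:dictionary}\,(d). Let $e$ be the exceptional class of slope~$\alpha$ and let $f$ be its rank. Then $d(e) = 3f\alpha$ is positive and coprime to~$f$. It suffices to show that $\gamma=e$ or $\chi(\gamma,e) \leqslant 0$.

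\smallskip \noindent
\emph{Case 1: $c/p > \alpha$.}
Here $\nu = xH$ with $\frac{1}{pf} \leqslant x < \frac{1}{2f^2}$, by~\eqref{e:interval}. Hence $p>2f$, $2fx<1$ and $x^2 < 3x$, and Proposition~\ref{p:ineq} applies.

\smallskip \noindent
\emph{Case 2: $c/p=\alpha$ and $p=f$.}
Here $\gamma = e - j[\co_{\pt}]$ for some integer~$j$. Since $1-2jf = \chi(L) \leqslant 1$, we have $j \geqslant 0$. So either $\gamma=e$, or $\chi(\gamma,e) = 1-jf \leqslant 0$.

\smallskip \noindent
\emph{Case 3: $c/p=\alpha$ and $p>f$.}
Now $\nu=0$, and Proposition~\ref{p:ineq} says nothing. We pass to a multiple of~$L$ and then perturb its slope.

The integer $p/f \geqslant 2$ divides $p$ and~$q$, so $\Sigma$ has at least two boundary circles. Since $\Sigma$ is connected, it carries a Morse function that is regular and constant along each boundary circle and has no interior extrema. We apply Lemma~\ref{l:multiple} to its differential, and then Lemma~\ref{l:bend} with a small rational capacity~$a$. The result is an $np$-pinwheel~$L'$ of type $3nc+1$ in the blow-up, with
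$$
\chi(L') \,=\, n^2\chi(L) + 1 - np .
$$
Intersecting with a line that avoids the core we see that $[L'] = ncH + jE$ for some~$j$, where $E$ is the exceptional class. By Lemma~\ref{l:dictionary}\,(c), $j \equiv 1$ modulo~$np$.

Let $\gamma'$ be the class attached to the lift $ncH+E$, and pull $e$ back to the blow-up. For this pair, $\nu = \frac{1}{np}E$. Therefore
$$
[\omega] \cdot \nu = \frac{a}{np}, \qquad c_1(X) \cdot \nu = \frac{1}{np}, \qquad \nu^2 = -\frac{1}{(np)^2} ,
$$
and Proposition~\ref{p:ineq} applies for every $n \geqslant 2$. Inserting these values into~\eqref{e:RR} we obtain
$$
0 \,\geqslant\, \chi(\gamma',e) \,=\, \frac{npf}{2} \Bigl( \frac{\chi(L)}{p^2} + \frac{1}{f^2} - \frac{2}{np} \Bigr) \,=\, n\,\chi(\gamma,e) - f .
$$
For $n=f+1$ this gives $\chi(\gamma,e) \leqslant 0$. Step~1 is proved.

\bigskip \noindent
{\bf Step 2.} \emph{The invariants of a stable sheaf are those of a pinwheel.}

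\medskip
Let $\ce$ be stable of rank~$p$ and degree~$c$. After a twist we have $-p < c \leqslant 0$. For $\ce = \co$ we take an embedded Lagrangian disc, so assume that $\ce \neq \co$. For $a \in \ZZ^3$ set
$$
\gamma_a \,=\, a_2\,[\Omega^1(1)] - a_1\,[\co(-1)] - a_3\,[\co] .
$$
These three bundles form a basis of $K(\CP^2)$, and
\begin{equation} \label{e:quiver}
\chi(\gamma_a,\gamma_a) \,=\, a_1^2+a_2^2+a_3^2 - 3a_1a_2 - 3a_2a_3 + 3a_1a_3 .
\end{equation}
Write $[\ce] = \gamma_a$. Then
$$
a_1 = -\chi(\ce(-2)), \qquad a_3 = -\chi(\ce), \qquad a_2-a_1 = -c, \qquad a_2-a_3 = p+c .
$$
By stability and Serre duality, $H^0$ and $H^2$ vanish for $\ce(-2)$, and for $\ce$ if $c<0$. If $c=0$, then $\chi(\ce) \leqslant 0$ by Theorem~\ref{t:DLP}. Hence
\begin{equation} \label{e:sector}
0 \leqslant a_1 \leqslant a_2 \qquad \mbox{and} \qquad 0 \leqslant a_3 < a_2 .
\end{equation}

We scale the symplectic form so that the moment triangle of~$\CP^2$ has the vertices
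$$
v_1 = (-1,-1), \qquad v_2 = (-1,2), \qquad v_3 = (2,-1) .
$$
For any $b \in \ZZ^3_{\geqslant 0}$ put $v(b) = -\sum b_iv_i$. Let $Q_b$ be the lattice polygon whose outer normals, weighted by lattice length, are $b_1v_1$, $b_2v_2$, $b_3v_3$ and~$v(b)$. Normals with the same direction are added, and $Q_b$ may degenerate to a segment. The triangle $T = Q_{(1,1,1)}$ has area~$\frac32$, and $Q_b$ is obtained from $(\max b_i)\,T$ by cutting off at most one corner. For our vector~$a$,
\begin{equation} \label{e:v}
v(a) \,=\, (a_2-a_1)\,v_1 + (a_2-a_3)\,v_3 \,=\, (2p+3c,-p) .
\end{equation}
Write $v(a) = kv$ with $v$ primitive and $k \geqslant 1$.

Choose $y_1,y_2,y_3$ on the unit circle such that $y_1y_2y_3$ is not a root of unity. Take a smooth projective toric surface whose fan contains $v_1,v_2,v_3,v$, and let $Y$ be its blow-up at the three points $(v_i,y_i)$. The cycle $\pp Y$ is anticanonical. Define the divisor class
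$$
C_a \,=\, [Q_a] - a_1E_1 - a_2E_2 - a_3E_3 ,
$$
where $[Q_a]$ is the toric class of the polygon. It has degree~$k$ on the component of $\pp Y$ given by~$v$, and degree zero on the other components. Comparing the area of~$Q_a$ with~\eqref{e:quiver} we find
\begin{equation} \label{e:square}
C_a^2 \,=\, 3a_2^2 - 3(a_2-a_1)(a_2-a_3) - \sum a_i^2 \,=\, -\chi(\gamma_a,\gamma_a) .
\end{equation}

We shall use the following consequence of Vieta's formula, applied to the edges of a Newton polygon.
\begin{itemize}
\item[$(*)$] If a curve in a toric surface avoids the fixed points, then the $y$-coordinates of its points on the toric boundary, taken with multiplicities, have product~$\pm1$.
\end{itemize}
For instance, a curve in $Y$ disjoint from~$\pp Y$ would have Newton polygon~$jT$ for some $j \geqslant 1$, and then $(y_1y_2y_3)^j = \pm1$. So \emph{every curve in $Y$ meets~$\pp Y$}.

Call a smooth connected curve in~$Y$ \emph{admissible} if it satisfies the hypothesis of Lemma~\ref{l:rotation}. The next lemma holds for every vector~$a$ satisfying~\eqref{e:sector}, whether or not it comes from a stable sheaf.

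\begin{lemma} \label{l:curvepin}
Let $p$ and $c$ be the rank and the degree of~$\gamma_a$. If the class $C_a$ contains an admissible curve~$C$, then $\CP^2$ contains a $p$-pinwheel~$L$ in class~$c$ with $\chi(L) = \chi(\gamma_a,\gamma_a)$.
\end{lemma}

\begin{proof}
The cylinder $Z(v_i,y_i)$ runs into the vertex~$v_i$. There it closes up to a Lagrangian disc~$\Lambda_i$, which in standard coordinates is $\{z_2 = e^{i\psi}\bar z_1\}$ for some~$\psi$. Lemma~\ref{l:rotation} gives a connected Lagrangian that ends in $k$ cylinders $Z(v,y)$, all oriented by the coordinate~$x$. By adjunction and~\eqref{e:square}, its Euler characteristic is
$$
\chi(C) - k \,=\, -C_a^2 \,=\, \chi(\gamma_a,\gamma_a) .
$$

If $c<0$, then by~\eqref{e:v} the ray through~$v$ hits the interior of the bottom edge $[v_1,v_3]$, and the component of $kv$ normal to this edge has length~$p$. We continue the cylinders to the edge, where by Lemma~\ref{l:straight} they form the core of a $p$-pinwheel.

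If $c=0$, then $v=v_3$ and $k=p$. The cylinders are the preimages of $p$ arcs in the $(t,y)$-cylinder of Section~\ref{ss:rays}. We continue these arcs disjointly in the complement of the line $\{y=y_3\}$, until they meet in one point at equal angles. Over this point we obtain the model~$L_{p,0}$.

To find the class of~$L$, we intersect it with the line over the edge $[v_1,v_2]$. By Lemma~\ref{l:rotation}, the result is $a_1\, \Lambda_1 \cdot H + a_2\, \Lambda_2 \cdot H$. Each $\Lambda_i$ meets the two toric lines through its vertex once, with opposite signs. The cyclic symmetry of the triangle lies in $\operatorname{SL}(2;\ZZ)$, and it permutes the oriented discs~$\Lambda_i$ up to the torus action. Hence $\Lambda_1 \cdot H = -\Lambda_2 \cdot H = \pm1$, and $[L] = \pm(a_1-a_2) = \pm c$. We orient $L$ so that the sign is positive.
\end{proof}

It remains to find an admissible curve. This is where stability enters.

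\begin{lemma} \label{l:nef}
If $\ce$ is exceptional, then $C_a$ is the class of an admissible curve. Otherwise $C_a$ is nef and $C_a^2>0$.
\end{lemma}

\begin{proof}
By \eqref{e:square} and Theorem~\ref{t:DLP}, we have $C_a^2=-1$ in the first case and $C_a^2>0$ in the second. The class $K_Y-C_a$ has negative degree on the nef class~$[T]$, so $h^2(C_a)=0$ and
\begin{equation} \label{e:h0}
h^0(C_a) \,\geqslant\, 1+\tfrac12 (C_a^2+k) \,\geqslant\, 1 .
\end{equation}
Thus $C_a$ is effective. Suppose that $R$ is an irreducible curve with $C_a \cdot R<0$. In the first case such a curve exists. We show that $R$ is admissible and lies in the class~$C_a$, which proves both assertions.

Since $C_a$ is effective, $R^2<0$. The curve $R$ is not a component of~$\pp Y$ and not one of the~$E_i$, because $C_a$ has non-negative degree on these. As $R$ meets~$\pp Y$, the adjunction formula shows that $R$ is smooth and rational, with $R^2=-1$ and $R \cdot \pp Y=1$. Set $b_i = R \cdot E_i \geqslant 0$. Then the Newton polygon of~$R$ is~$Q_b$, the vector $v(b)$ generates the ray of the component of $\pp Y$ met by~$R$, and $R$ lies in the class~$C_b$.

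Assume first that $v(b)$ is not in the open cone spanned by $v_1$ and~$v_3$. Outside this cone, the support functions of $Q_a$ and $a_2T$ agree. Computing intersection numbers as mixed areas we get $[Q_a] \cdot [Q_b] = a_2\, [T] \cdot [Q_b] = 3a_2 \max b_i$. By~\eqref{e:sector},
$$
C_a \cdot C_b \,=\, 3a_2 \max b_i - \sum a_ib_i \,\geqslant\, 0 ,
$$
a contradiction.

So $v(b)$ lies in this open cone, that is, $b_2>b_1$ and $b_2>b_3$. By~$(*)$, the point $R \cap \pp Y$ has $|y|=1$, and so $R$ is admissible. By Lemma~\ref{l:curvepin} and Step~1, $\gamma_b$ is the class of a stable sheaf~$\cf$. Its slope lies in~$(-1,0)$.

The polygons $Q_a$ and $Q_b$ are now cut at the same corner. Hence $Q_a+Q_b$ is the union of $Q_{a+b}$ and a triangle of area $\frac12|\det(v(a),v(b))|$. By \eqref{e:v} and~\eqref{e:RR},
$$
|\det(v(a),v(b))| \,=\, |\chi(\ce,\cf) - \chi(\cf,\ce)| .
$$
Polarizing~\eqref{e:square} we therefore obtain
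\begin{equation} \label{e:min}
C_a \cdot C_b \,=\, -\min \bigl\{ \chi(\ce,\cf), \chi(\cf,\ce) \bigr\} .
\end{equation}
Both Euler characteristics are thus positive. The slopes of $\ce$ and $\cf$ differ by less than~$3$, so both groups $\Ext^2$ vanish by Serre duality. It follows that there are non-zero morphisms in both directions between these stable sheaves. Hence $\cf \cong \ce$ and $b=a$.
\end{proof}

Assume now that $C_a$ is nef with $C_a^2>0$. Then $H^1(Y,K_Y+C_a)=0$ by the Kawamata--Viehweg vanishing theorem, and so every section of $C_a$ over~$\pp Y$ extends to~$Y$. The sections over the cycle~$\pp Y$ are the polynomials of degree at most~$k$ in the coordinate~$y$ on the component of~$v$ whose two extreme coefficients have a fixed non-zero ratio. In other words, the members of $|C_a|$ cut out on~$\pp Y$ all $k$-tuples in~$\CC^*$ with a certain fixed product. By~$(*)$, this product has modulus one.

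The general member of $|C_a|$ is smooth. To see this we use Harbourne's theorem \cite[Theorem~III.1]{Har97} on a nef class~$C$ on a rational surface with an effective anticanonical divisor. If $-K \cdot C \geqslant 2$, then $|C|$ has no base points. If $-K \cdot C = 1$ and $|C|$ has no fixed component, then it has a single base point, which lies on the anticanonical divisor.

For $k \geqslant 2$ we conclude by Bertini's theorem. For $k=1$, the general member meets $\pp Y$ in one point, where it is smooth. It is irreducible, because every curve meets~$\pp Y$, and it moves by~\eqref{e:h0}. So there is no fixed component, and Bertini's theorem applies again. In both cases the members are connected, since $C_a$ is nef and big.

The smooth members therefore cut out a non-empty Zariski open set of the $k$-tuples with the given product. Among these tuples, those on the unit circle are Zariski dense. Some smooth member thus meets $\pp Y$ in $k$ distinct points with $|y|=1$, none of them on an~$E_i$. (The last condition is an issue only if $v=v_3$. For $k \geqslant 2$ it holds generically, and for $k=1$ it holds by~$(*)$, since $y_1y_2y_3$ is not a root of unity.) This member is admissible, and Lemma~\ref{l:curvepin} completes Step~2 and the proof of Theorem~\ref{t:main}. \qed

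\begin{proof}[Proof of Corollary~\ref{c:R4}]
After scaling, a pinwheel in~$\RR^4$ lies in a Darboux ball in~$\CP^2$, where its class is zero. Corollary~\ref{c:explicit} with $f=1$ and $x=0$ gives $b_1(L) \geqslant p^2+1$.

For sharpness take a Lagrangian torus in~$\RR^4$ and a closed one-form on it whose zeros are one centre and one saddle. Remove a small open disc around the centre that is bounded by a leaf. This leaves a $1$-pinwheel with $\chi=-1$. Lemma~\ref{l:multiple} with $n=p$ turns it into a $p$-pinwheel with $\chi=-p^2$. The complement of its core is connected, since any two of the $p$ graphs meet.
\end{proof}

\begin{remarks}
{\bf 1.}
For a null-homologous Klein bottle, Case~3 of Step~1 is particularly short. Two parallel copies of the bottle are joined by Lemma~\ref{l:bend} to a $4$-pinwheel with $\chi=-3$ in the class~$E$ of a small blow-up, and Proposition~\ref{p:ineq} excludes this pinwheel.

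\medskip \noindent
{\bf 2.}
The Euler form of~$K(\CP^2)$ appears as an intersection form in both steps, in \eqref{e:form} and in~\eqref{e:min}. The correspondence we prove is nevertheless only numerical: we do not attach a particular sheaf to a pinwheel. We also make no claim about Lagrangian cycles with several core circles.

\medskip \noindent
{\bf 3.}
The proofs of Lemma~\ref{l:dictionary} and Proposition~\ref{p:ineq} apply without change to every rational surface with a K\"ahler form of rational class.

\begin{question*}
Are the invariants of the Lagrangian pinwheels in such a surface $(X,\omega)$ always those of sheaves that are semistable with respect to~$[\omega]$?
\end{question*}
\end{remarks}

\appendix

\section{Donaldson divisors in the complement of a pinwheel}

For smooth isotropic submanifolds, the following result is due to Auroux, Gayet and Mohsen~\cite{AGM01}. We follow their proof. The new point is that the contributions of the different sheets do not cancel near the core.

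\begin{proposition} \label{p:divisor}
Let $L$ be a Lagrangian pinwheel in a closed symplectic four-manifold $(X,\omega)$ with rational~$[\omega]$. Then $X \setminus L$ contains a closed connected symplectic surface dual to a positive multiple of~$[\omega]$.
\end{proposition}

\begin{proof}
After scaling~$\omega$, there is a Hermitian line bundle~$\cl$ with a connection of curvature~$-i\omega$. Choose a compatible almost complex structure for which $\tau+i\theta$ and $z$ are holomorphic near the core. Let $g$ be the associated metric, and let $d_m$ be the distance of $g_m = mg$.

Recall that sections $s_m$ of $\cl^m$ are \emph{asymptotically holomorphic} if, with respect to~$g_m$, they are bounded in~$C^2$ and $\bar\pp s_m$ is $O(m^{-1/2})$ in~$C^1$. By \cite{Do96,Au97}, such a sequence has arbitrarily small uniform perturbations whose zero sets are, for large~$m$, connected symplectic surfaces. It therefore suffices to find asymptotically holomorphic sections with $|s_m| \geqslant \mathrm{const} > 0$ on~$L$.

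Since $L$ is isotropic, the holonomy of $\cl^m$ defines a character of~$H_1(L;\ZZ)$. Let $m$ be a multiple of the order of the torsion subgroup. Then this character lies in the identity component of the character group, which is a compact torus. It is hence the holonomy of a closed one-form near~$L$ that is bounded independently of~$m$. Correcting the connection by this form and using parallel transport, we obtain a continuous unit section $t_m$ of $\cl^m|_L$ whose covariant derivative along~$L$ is $O(m^{-1/2})$ with respect to~$g_m$.

For $x' \in L$ let $\sigma_{m,x'}$ be Donaldson's peak section at~$x'$, normalized by $\sigma_{m,x'}(x') = t_m(x')$. It satisfies the above estimates with an additional factor $e^{-d_m(\cdot,x')^2/5}$, and it can be chosen piecewise continuously in~$x'$. Define
$$
s_m \,=\, \int_L \sigma_{m,x'} \; d\mathrm{area}_{g_m}(x') .
$$
The $g_m$-area of the part of~$L$ in a $g_m$-ball of radius~$R$ is $O(R^2)$, uniformly in~$m$. Hence the $s_m$ are asymptotically holomorphic.

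Suppose that $|s_m(x_m)| \to 0$ for a sequence of points $x_m \in L$. After passing to a subsequence, $(X,g_m,L,x_m)$ converges to $\CC^2$ with a subset~$L_\infty$. If the $g_m$-distance from $x_m$ to the core tends to infinity, then $L_\infty$ is the plane~$\RR^2$. Otherwise it is, after a translation,
$$
L_\infty \,=\, \RR \times \bigcup_{j=0}^{p-1} \eta^j\, \RR_{\geqslant 0}, \qquad \eta = e^{2\pi i/p} .
$$
We use the radial gauge on~$\CC^2$. Its connection form vanishes along~$L_\infty$, so $t_m$ converges to a constant, which we take to be~$1$. The peak section at~$x'$ converges to
$$
x \,\mapsto\, \exp \bigl( -\tfrac14|x|^2 + \tfrac12\, x \cdot \overline{x'} - \tfrac14|x'|^2 \bigr) .
$$
By dominated convergence, $|s_m(x_m)|$ tends to the modulus of the integral of this kernel over $x' \in L_\infty$, at some point $x \in L_\infty$. For the plane, this integral is~$4\pi$. In the other case we can assume by symmetry that $x=(0,r)$ with $r \geqslant 0$. The integral is then
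$$
2\sqrt\pi \int_0^\infty e^{-(r^2+t^2)/4} \sum_{j=0}^{p-1} e^{rt\eta^j/2} \, dt
\,=\,
2\sqrt\pi\, p \int_0^\infty e^{-(r^2+t^2)/4} \sum_{n=0}^\infty \frac{(rt/2)^{pn}}{(pn)!} \, dt \,>\, 0 .
$$
This contradiction proves the lower bound.
\end{proof}

\end{document}
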